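\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Le}[Th]{Lemma}
\newcommand{\p}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\E}{\mathcal E}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Br}{\operatorname{Br}}

\begin{document}

\title{\bf Sharp growth estimates for\\ relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\small {\bf Abstract.}
We show that the $n$-ball of a finitely generated non-elementary subgroup of a relatively hyperbolic group has at most $C\omega^{n+1}$ elements, where $\omega$ is its growth rate and $C$ depends only on the ambient group. This dependence cannot be removed: we construct non-elementary hyperbolic groups with growth rates arbitrarily close to $1$.}

\section{Introduction}

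Let $H$ be a group generated by a finite set $S$. Write $S(n)$ for the set of elements of word length at most $n$, and $\beta(H,S,n)$ for its cardinality. The growth rate of $(H,S)$ is $\omega(H,S)=\lim_n\beta(H,S,n)^{1/n}$. By submultiplicativity, $\omega(H,S)^n\le\beta(H,S,n)$ for all $n$. The group $H$ has \emph{uniform exponential growth} if $\inf_S\omega(H,S)>1$.

M. Koubi (\cite{K}) proved uniform exponential growth for non-elementary hyperbolic groups, and X. Xie (\cite{X}) for non-elementary relatively hyperbolic groups $G$. Y. Cui, Y. Jiang and W. Yang (\cite{CJY}), extending \cite{AL}, improved this to $\omega(H,S)\ge|S|^\kappa$ for all non-elementary $H\le G$, with some $\kappa=\kappa(G)>0$; see also \cite{F} and \cite{WY}. We prove the following sharp form of these results.

\begin{Th}\label{main}
For each relatively hyperbolic group $G$ there is a constant $C$ with the following property. Let $S\subset G$ be a finite set generating a non-elementary subgroup $H$, and let $\omega=\omega(H,S)$. Then:\newline
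\emph{(1)} there is an elementary subgroup $E\le G$ such that, for all $n\ge0$, the ball $S(n)$ is covered by at most $C\omega^n$ left cosets of $E$;\newline
\emph{(2)} $\omega^n\le\beta(H,S,n)\le C\omega^{n+1}$ for all $n\ge0$.
\end{Th}

Since $\beta(H,S,n)\ge n+1$, part (2) gives $\omega\ge2^{1/\lceil2C\rceil}$, which contains Xie's theorem. For $n=1$ it gives $\omega\ge(|S|/C)^{1/2}$. Part (1) gives the linear bound $\omega\ge|S|/(Ct)$ when no coset of an elementary subgroup contains more than $t$ elements of $S$. The exponents $n+1$ and $1/2$ are optimal in every non-elementary $G$. Indeed, if $x,y$ freely generate a subgroup and $S=\{x,x^2,\dots,x^N,y\}$, then $\omega=2\sqrt N+1$, while $\beta(H,S,n)\ge N^{(n+1)/2}$ for odd $n$.

One may ask next for a lower bound on $\omega$ that is independent of $G$ as well. For hyperbolic groups this is a well-known question, posed for instance by D. Osin (\cite{O}); see \cite{SS} for a recent discussion. We answer it in the negative. In particular, the constant in Theorem \ref{main} has to depend on $G$.

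\begin{Th}\label{small}
For every $\epsilon>0$ there is a non-elementary hyperbolic group $G$, generated by a set $S$ of six involutions, with $\omega(G,S)<1+\epsilon$.
\end{Th}

Our examples have large finite subgroups, and we do not settle the question for torsion-free hyperbolic groups.

To prove Theorem \ref{main} we choose about $\omega^n$ random boundary points and show that the rays to these points detect a definite proportion of the cosets meeting $S(n)$. See Sections \ref{prel}--\ref{count}. The proof of Theorem \ref{small} is independent of this, and has three steps:\newline
Step 1: A right-angled Coxeter group has finite quotients from which all small configurations can be lifted. See Proposition \ref{lift}.\newline
Step 2: An irreducible right-angled Coxeter group of rank at least $3$ has a non-elementary hyperbolic quotient that keeps all its symmetries. See Proposition \ref{quot}.\newline
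Step 3: Certain finite extensions of such Coxeter groups have growth rates close to $1$. See Proposition \ref{slow}.

The closest earlier work is as follows. For hyperbolic $G$, the bound $\omega\ge(|S|/C)^{1/2}$ follows from T. Delzant and M. Steenbock (\cite{DS}). For $H=G$ and a fixed $S$, an upper bound $C(S)\omega^n$ is known (\cite{Y}). The separator argument of K. Fujiwara and Z. Sela (\cite{FS}, \cite{F}) leads to bounds of the form $C\omega^{n+b}$ with a large $b$. R. Sauer and E. Schesler (\cite{SS}) proved that the infimal growth rates of the acylindrically hyperbolic groups $\operatorname{Aut}(F_{2^n})$ tend to $1$. Step 3 uses their idea of combining the level actions of Grigorchuk's group with the estimate of L. Bartholdi and A. Erschler (\cite{BE}). Step 1 adapts the unfolding method of T. Januszkiewicz and J. \'Swi\k{a}tkowski (\cite{JS}) to the presence of commutation relations, and is akin to M. Otto's construction of finite groups without short coset cycles (\cite{Ot}). In Step 2 hyperbolicity is deduced from a lifting property, as in \cite{BHMS}.

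{\bf Notation:} We write $|\ga|$ for the length of a geodesic segment $\ga$, and $(x|y)$ for the Gromov product at a fixed base point $o$. For a subset $A$ and a subgroup $E$ of a group, $|AE/E|$ is the number of left cosets of $E$ meeting $A$.

\section{Horoballs and elementary subgroups}\label{prel}

Here we collect the facts about relatively hyperbolic groups that we need. Our references are \cite{B} and, for hyperbolic spaces, \cite{CDP} and \cite{GH}.

As in \cite{X}, the group $G$ acts properly discontinuously by isometries on a proper geodesic hyperbolic space $X$, and the action on $\p X$ is geometrically finite. For a hyperbolic element $f$, let $E(f)$ be the stabilizer of its pair of fixed points. Let $\E$ consist of the groups $E(f)$ and the stabilizers of parabolic points. A subgroup is \emph{elementary} if it is finite or lies in a member of $\E$. A hyperbolic element fixes no parabolic point, and the fixed pairs of two hyperbolic elements are equal or disjoint. Stabilizers of boundary points are elementary. Non-elementary subgroups contain free groups of rank two.

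Fix $\delta\ge1$ such that points of a geodesic triangle with the same image in the comparison tripod are at most $\delta$ apart, and $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$ on $X\cup\p X$. Until the end of Section \ref{count}, $c$ denotes constants depending only on $\delta$, and $C$ constants depending only on the action of $G$ on $X$. Their values may change from one occurrence to the next. An isometry $f$ is hyperbolic if $d(x,f^2x)\ge d(x,fx)+6\delta$ for some $x$ (\cite[Lemma 9.2.2]{CDP}). A union of at most $100$ rays from $o$ can be approximated by a tree with additive error $c$ (\cite[Chapter 2]{GH}).

\begin{Prop}[{Bowditch, \cite[Proposition 6.13]{B}}]
For every $r>0$ there is a $G$-invariant family of closed horoballs, one at each parabolic point and pairwise at distance at least $r$, such that $G$ acts cocompactly on the complement $Y$ of their interiors.
\end{Prop}

Horoballs are $c$-quasiconvex and contain no complete geodesic. We fix such a family, with $r\ge10\delta$ so large that the nearest point projection of one horoball to another has diameter at most $c$. A connected set missing $Y$ lies in a single horoball. By cocompactness, for each $D$ there is an integer $k(D)$ such that at most $k(D)$ elements of $G$ move any given point of $Y$ by at most $D$. Put $k=k(8\delta)$.

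\section{Almost stabilizers of segments}

In this section we study the elements that almost preserve a segment. For a geodesic $\ga:[0,\ell]\to X$ with $\ell>0$, let $Z(\ga)$ be the set of $g\in G$ moving both endpoints by at most $\ell/100$. We prove two results.

\begin{Prop}\label{halves}
Every such segment $\ga$ has a subsegment of length at least $|\ga|/6$, with halves $\ga_1,\ga_2$, such that $Z(\ga_1)\cup Z(\ga_2)$ is covered by $C$ left cosets of a subgroup that is trivial or belongs to $\E$.
\end{Prop}

\begin{Prop}\label{two}
If $E\in\E$, $s\in G\setminus E$ and $A\subset G$ is finite, then
$$|A|\le C\,\big(|AE/E|+|AsE/E|\big).$$
\end{Prop}

For $g\in Z(\ga)$ put $\tau(g)=d(\ga(0),g\ga(\ell))-\ell$. Then $|\tau(g)|\le\ell/100$. Comparing $\ga$ and $g\ga$ with a geodesic from $\ga(0)$ to $g\ga(\ell)$ gives
\begin{equation}\label{shift}
d\big(g\ga(t),\ga(t+\tau(g))\big)\le2\delta\qquad(\ell/50\le t\le49\ell/50).
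\end{equation}
We say that $\ga$ has \emph{type} $E\in\E$ if either $\ga$ lies in a horoball with stabilizer $E$, or $E=E(f)$ for a hyperbolic $f$ moving both endpoints of $\ga$ by at most $\ell/(100k)$. The next lemma uses a standard pigeonhole argument, which also appears in \cite{X}.

\begin{Le}\label{type}
If $\ga$ has type $E$, then $Z(\ga)\subset E$.
\end{Le}

\begin{proof}
If the middle third of $\ga$ lies in a horoball, then by (\ref{shift}) and separation every element of $Z(\ga)$ preserves that horoball. This settles the first case. In the second case it shows that the middle third contains a point $p=\ga(t)\in Y$, since $f$ preserves no horoball.

Let $u\in Z(\ga)$ and $0\le i\le k$. Then $f^i\in Z(\ga)$, and both $f^iup$ and $uf^ip$ are within $4\delta$ of $\ga(t+\tau(u)+\tau(f^i))$. So the $k+1$ elements $f^{-i}u^{-1}f^iu$ move $p$ by at most $8\delta$, and two of them coincide. Hence $u$ commutes with a nonzero power of $f$, and $u\in E(f)$.
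\end{proof}

\begin{proof}[Proof of Proposition \ref{halves}]
If both halves $\sigma$ of $\ga$ satisfy $|Z(\sigma)|\le40k\cdot k(104\delta)$, take $\ga$ itself and the trivial subgroup. Otherwise let $\sigma:[0,\ell]\to X$ be a half violating this bound, and let $\sigma'$ be its middle third. By Lemma \ref{type} it is enough to show that the two halves of $\sigma'$ have a common type. This is clear if $\sigma'$ lies in a horoball, so assume that it contains a point $p\in Y$.

If $g,h\in Z(\sigma)$ and $|\tau(g)-\tau(h)|\le100\delta$, then $g^{-1}h$ moves $p$ by at most $104\delta$. Dividing $[-\ell/100,\ell/100]$ into $40k$ equal intervals, we therefore find $g,h\in Z(\sigma)$ such that $\tau=\tau(h)-\tau(g)$ satisfies $100\delta<\tau\le\ell/(2000k)$. Put $f=g^{-1}h$. By (\ref{shift}), $d(f\sigma(t),\sigma(t+\tau))\le4\delta$ for $\ell/4\le t\le3\ell/4$. For $x=\sigma(\ell/2)$ we get $d(x,fx)\le\tau+4\delta$ and $d(x,f^2x)\ge2\tau-8\delta$, so $f$ is hyperbolic. It moves each point of $\sigma'$ by at most $2\tau\le(\ell/6)/(100k)$. Thus both halves of $\sigma'$ have type $E(f)$.
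\end{proof}

\begin{proof}[Proof of Proposition \ref{two}]
Let $\alpha$ be the horoball preserved by $E$, or the union of the geodesics joining the pair of points preserved by $E$. Let $\pi$ be the set-valued nearest point projection to $\alpha$, and $\Pi=\pi(s\alpha)$. We use a form of Behrstock's inequality: if $d(x,s\alpha)\le d(x,\alpha)$, then $\pi(x)$ lies within some $c_0=c$ of $\Pi$. This holds because the ball of radius $d(x,\alpha)$ about $x$ meets $s\alpha$ and has projection of diameter at most $c$.

We claim that for every $p\in\alpha$ the set $E_p=\{e\in E:d(ep,\Pi)\le c_0\}$ has at most $C$ elements. Assume this. Then each left coset of $E$ contains at most $C$ elements $a$ with $d(a^{-1}o,s\alpha)\le d(a^{-1}o,\alpha)$: if $a$ and $ae^{-1}$ are two of them and $p\in\pi(a^{-1}o)$, then $e\in E_p$. If $a$ fails this inequality, then $as$ satisfies it with $s^{-1}$ in place of $s$. The proposition follows.

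We now prove the claim. If $\alpha$ is a horoball, then $\Pi\subset Y$ has diameter at most $c$, so $|E_p|\le k(c)$.

Otherwise $\alpha$ lies within $c$ of a complete geodesic $\lambda\subset\alpha$. Let $E^+\le E$ be the subgroup, of index at most two, fixing both ends of $\lambda$. An element of $E^+$ moves all points within $c$ of $\lambda$ by the same amount, up to an error $c$, and it is hyperbolic once this amount exceeds some $c$. Since $\lambda$ meets $Y$, at most $k(D+c)$ elements of $E^+$ move a given point of $\alpha$ by at most $D$. Fix $D$, depending only on $\delta$, much larger than these constants $c$. Let $\ell=\operatorname{diam}\Pi$, which is finite. If $\ell\le10^3kD$, the claim follows at once.

If $\ell>10^3kD$, then $\lambda$ contains a segment $\ga$ of length at least $\ell/2$ whose endpoints are within $c$ of $s\alpha$. The points $ep$, $e\in E_p$, lie within $c$ of a segment of length $2\ell$, so they are covered by $C$ sets of diameter $\ell/(10^3k)$. If $|E_p|$ exceeds a suitable $C$, we thus find $e,e'\in E_p$ with
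$$f=e'e^{-1}\in E^+,\qquad D\le d(ep,e'p)\le\ell/(10^3k).$$
Then $f$ is hyperbolic, and both $f$ and $sfs^{-1}$ move the endpoints of $\ga$ by at most $\ell/(500k)$. So $\ga$ has type $E=E(f)$, and Lemma \ref{type} gives $sfs^{-1}\in E$. Hence $s$ preserves the fixed pair of $f$, contradicting $s\notin E$.
\end{proof}

\section{Counting cosets}\label{count}

In this section we prove Theorem \ref{main}. Let $S$, $H$ and $\omega$ be as in its statement; note that $\omega>1$.

\subsection{A measure on the boundary}

We first apply Patterson's construction to the word length $|\cdot|$ of $(H,S)$.

\begin{Le}\label{meas}
There is a probability measure $\nu$ on $\p X$, without atoms, such that $g_*\nu\le\omega^{|g|}\nu$ for all $g\in H$.
\end{Le}

\begin{proof}
The sizes of spheres in $H$ are submultiplicative, so the $n$-th sphere has at least $\omega^n$ elements. Hence $\sum_{h\in H}t^{-|h|}$ is finite for $t>\omega$ and tends to infinity as $t\downarrow\omega$. Put mass $t^{-|h|}$ at $ho$ for each $h$, and normalize to get a probability measure $\nu_t$. Then $g_*\nu_t\le t^{|g|}\nu_t$. A weak limit $\nu$ as $t\downarrow\omega$ is supported on $\p X$ and satisfies the required inequality.

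Let $\xi\in\p X$. Its stabilizer is finite or lies in some $E\in\E$, and in the latter case $S\not\subset E$. By Proposition \ref{two} there is therefore $\epsilon>0$ with $|S(n)\xi|\ge\epsilon\omega^n$ for all $n$. Every point of $S(n)\xi$ has mass at least $\omega^{-n}\nu(\{\xi\})$, so
$$1\ge\nu(\{\xi\})\,(1-\omega^{-1})\sum_{n\ge0}|S(n)\xi|\,\omega^{-n}.$$
The series diverges, so $\nu(\{\xi\})=0$.
\end{proof}

For distinct $\xi,\eta,\zeta\in\p X$ choose, in a Borel way, a point $m(\xi,\eta,\zeta)$ within $c$ of all three sides of the ideal triangle they span. Fix a sufficiently large $c_1=c_1(\delta)$. We call $(\xi,\eta,\zeta)$ \emph{adapted} to a segment $yz$, possibly a single point, if $y$ and $z$ lie within $c_1$ of a geodesic $\xi\eta$ and $d(y,m(\xi,\eta,\zeta))\le d(y,z)+c_1$.

\begin{Le}\label{adapt}
There is a segment $\ga$ such that the triples adapted to $\ga$ have $\nu^3$-measure at least $\theta=100^{-9}$.
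\end{Le}

\begin{proof}
Given $100$ distinct boundary points, approximate the rays to them by a tree. Make the subtree spanned by the ends trivalent by inserting edges of length zero. As $100>1+2^6$, some line in it has at least seven branch points. Let $\xi_1,\xi_9$ be its ends, and let $\xi_2,\dots,\xi_8$ be ends of seven side branches, in order. Then $(\xi_1,\xi_9,\xi_5)$ is adapted to a segment from $m(\xi_2,\xi_3,\xi_4)$ to $m(\xi_6,\xi_7,\xi_8)$.

Independent points with law $\nu$ are almost surely distinct. By the union bound, nine such points $\xi_1,\dots,\xi_9$ have the above property with probability at least $\theta$. By Fubini's theorem we can fix the six points that determine the segment.
\end{proof}

\subsection{Branching of rays}

For each $v\in\p X$ fix a ray $ov$. For a finite $V\subset\p X$, a number $r>0$ and an integer $K\ge1$, let $\Br(V)$ be the set of points $p$ such that $p\in ov$ and $|d(o,p)-(v|v')|\le Kr$ for some $v,v'\in V$. The next lemma is a coarse version of the fact that a tree has fewer branch points than ends. It is in the spirit of the counting lemma of Benjamini and Schramm (\cite{BS}).

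\begin{Le}\label{branch}
If $r$ is large compared with $\delta$, then $\Br(V)$ is covered by $(3K+7)|V|$ balls of radius $2r$.
\end{Le}

\begin{proof}
Put $V_j=\emptyset$ for $j<0$. For $j\ge0$ let $V_j$ be a maximal subset of $V$ that contains $V_{j-1}$ and whose distinct points have products at most $jr$. Each $v\in V$ then has a point $\pi_j(v)\in V_j$ with $(v|\pi_j(v))>jr$.

Let $p,v,v'$ be as in the definition of $\Br(V)$, with $(j-1)r\le d(o,p)<jr$, and put $w=\pi_j(v)$. Then $p$ is within $2r$ of the point of $ow$ at distance $jr$ from $o$. So it suffices to count the pairs $(j,w)$ that arise. Put $i=j-K-3$. At most $(K+3)|V|$ pairs have $w\in V_j\setminus V_i$.

Suppose that $w\in V_i$, and put $j'=j+K+1$. Since $(v|v')<(j+K)r$, we have $\pi_{j'}(v)\ne\pi_{j'}(v')$. One of these two points, say $u$, differs from $w$. Moreover
$$(u|w)\ge(j-K-1)r-2\delta>ir+\delta.$$
Hence $u\in V_{j'}\setminus V_i$, and $w$ is the only point of $V_i$ whose product with $u$ exceeds $ir+\delta$. So $(j,u)$ determines $(j,w)$, and there are at most $(2K+4)|V|$ such pairs $(j,u)$.
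\end{proof}

\begin{Le}\label{cover}
For every segment $\ga=yz$ there is a subgroup $E$, trivial or in $\E$, with the following property. For every finite $V\subset\p X$, the set
$$A(V)=\{a\in G:a^{-1}V\text{ contains a triple adapted to }\ga\}$$
is covered by $C|V|$ left cosets of $E$.
\end{Le}

\begin{proof}
Let $\ell=|\ga|$ and let $\ell_0=\ell_0(\delta)$ be large. Cover $\Br(V)$ by balls as in Lemma \ref{branch}, with $r=\max\{\ell,\ell_0\}/10^4$ and $K=3\cdot10^4$.

Let $a\in A(V)$, and let $(v_1,v_2,v_3)\in V^3$ be adapted to $a\ga$. For $i=1,2$ let $\rho_i$ be the part of $ov_i$ at distance at least $(v_1|v_2)$ from $o$. Then $a\ga$ lies within $c$ of $\rho_1\cup\rho_2$. We claim that each $p\in\rho_i$ within $c$ of $a\ga$ belongs to $\Br(V)$. In an approximating tree the line $v_1v_2$ is $\rho_1\cup\rho_2$, and the center $m$ of the triple lies on it within $2\ell+c$ of $p$. If $m$ is an interior point of $\rho_i$, it is at distance $(v_i|v_3)$ from $o$. If not, the common initial point of $\rho_1$ and $\rho_2$ lies between $p$ and $m$. In both cases $|d(o,p)-(v_i|v_j)|\le2\ell+c\le Kr$ for some $j$, as claimed.

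Suppose that $\ell<\ell_0$. Each $ay$ lies within $c$ of one of the balls. So $A(V)$ splits into $C|V|$ classes such that, for $a,b$ in one class, $a^{-1}b$ moves $y$ by at most $D=4r+c$. If $d(y,Y)\le D$, there are at most $k(3D)$ such elements, and we take $E$ trivial. If not, they all preserve the horoball containing $y$, and we take $E$ to be its stabilizer.

Suppose that $\ell\ge\ell_0$, and take $\ga_1,\ga_2$ and $E$ from Proposition \ref{halves}. For some $j$, the segment $a\ga_j$ lies within $c$ of a single $\rho_i$. Classify $a$ by this $j$, by which endpoint of $\ga_j$ is sent farther from $o$, and by a ball within $c$ of the image of that endpoint. There are at most $C|V|$ classes. For $a,b$ in one class, the farther endpoints of $a\ga_j$ and $b\ga_j$ are at most $4r+c$ apart. Both segments follow rays from $o$ and have the same length, so by thinness of triangles the same holds for the nearer endpoints. Since $4r+c\le\ell/2000\le|\ga_j|/100$, we get $a^{-1}b\in Z(\ga_j)$. Thus each class is covered by $C$ cosets of $E$.
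\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\nu$, $\ga$ and $E$ from Lemmas \ref{meas}, \ref{adapt} and \ref{cover}. Fix $j$ with $(1-\theta)^j\le1/4$. Let $V$ consist of $\lceil100j\omega^n\rceil$ independent points with law $\nu$.

Fix $a\in S(n)$. Keep each $v\in V$ with probability $\omega^{-n}\frac{d(a_*\nu)}{d\nu}(v)\le1$. The number of points kept is binomial with mean at least $100j$, so it is at least $3j$ with probability at least $3/4$. Given their number, the points kept are independent with law $a_*\nu$. Splitting $3j$ of them into triples, we see that $a\in A(V)$ with probability at least $1/2$.

Hence the expected number of left cosets of $E$ meeting $A(V)\cap S(n)$ is at least $\frac12|S(n)E/E|$. By Lemma \ref{cover} it is at most $C\omega^n$. This proves (1), and also (2) when $E$ is trivial. If $E\in\E$, choose $s\in S\setminus E$. Proposition \ref{two} then gives
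$$|S(n)|\le2C\,|S(n+1)E/E|\le C\omega^{n+1}.\qedhere$$
\end{proof}

\section{Finite quotients of Coxeter groups}

In this section we carry out Step 1. Let $W$ be a right-angled Coxeter group with finite standard generating set $\Sigma$. For $a\in\Sigma$, let $\lk a$ be the set of generators other than $a$ that commute with $a$. For $J\subset\Sigma$ let $W_J=\langle J\rangle$, and let $\rho_J:W\to W_J$ be the retraction killing the other generators. A \emph{symmetry} is an automorphism of $W$ preserving $\Sigma$. All $W$-sets are right $W$-sets.

Let $Q$ be a quotient of $W$, and let $Q_T$ be the image of $W_T$. A \emph{lift} of $F\subset Q$ is a section $s:F\to W$ of the quotient map such that
$$x^{-1}y\in Q_T\ \Longrightarrow\ s(x)^{-1}s(y)\in W_T\qquad(x,y\in F,\ T\subset\Sigma).$$
Lifts can be translated on the left. In particular, a subset of $Q_J$ that has a lift has one with values in $W_J$.

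\begin{Prop}\label{lift}
For all integers $m,b\ge2$ there is a normal subgroup $N$ of finite index in $W$, invariant under all symmetries, such that:\newline
\emph{(1)} $N$ acts trivially on every $W$-set with at most $b$ points;\newline
\emph{(2)} every subset of $W/N$ with at most $m$ elements has a lift.
\end{Prop}

We use the following standard facts (\cite[Section 2.3]{AB}, specialized to the right-angled case). A double coset $W_JwW_T$ has a unique shortest element $d$. Each of its elements can be written as $udv$, with $u\in W_J$, $v\in W_T$ and with the lengths adding. Finally,
\begin{equation}\label{kil}
W_J\cap dW_Td^{-1}=W_L,\quad\text{where } L=\{a\in J\cap T:d\in W_{\lk a}\}.
\end{equation}

\subsection{The construction}

Put $q=2^{|\Sigma|+2}$, $m_{|\Sigma|}=m$ and $m_{r-1}=q^{m_r}m_r$. We define normal subgroups $N_I$ of finite index in $W_I$ by induction on $r=|I|$, starting with $N_\emptyset=1$. Let $b_r$ be the maximum of $b$ and the indices $[W_J:N_J]$ with $|J|<r$. Call a $W_I$-set \emph{admissible} if it has at most $b_r^{m_r}$ points and $N_J$ acts trivially on it for all $J\subsetneq I$. Let $N_I$ be the intersection of the kernels of all admissible actions. Put $N=N_\Sigma$ and $Q=W/N$.

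The group $N$ is invariant under symmetries. A $W$-set with at most $b$ points is admissible for every $I$, by induction on $|I|$. This gives (1). In particular, no generator is trivial in $Q$.

For $J\subset I$ we have $N_J\subset N_I$, and we claim that $\rho_J(N_I)\subset N_J$. By induction on $|I|$, $\rho_J(N_L)=\rho_{J\cap L}(N_L)\subset N_J$ for all $L\subsetneq I$. So for $J\subsetneq I$ the action of $W_I$ on $W_J/N_J$ through $\rho_J$ is admissible, which proves the claim. Therefore $Q_J=W_J/N_J$, the retractions descend to $Q$, and $Q_J\cap Q_T=Q_{J\cap T}$.

We prove by induction on $r=|I|$ that every subset of $Q_I$ with at most $m_r$ elements has a lift. The case $I=\emptyset$ is trivial, and the case $I=\Sigma$ is (2). For the rest of this section we fix $I$ and assume the statement for its proper subsets. All sets of generators below are subsets of $I$.

\subsection{Tiles}

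A nonempty set $P\subset Q_I$ is a \emph{tile} if the rule
$$p*a=\begin{cases}pa&\text{if }pa\in P,\\ p&\text{otherwise}\end{cases}\qquad(p\in P,\ a\in I)$$
extends to a transitive action of $Q_I$ on $P$. Deleting from a word the letters that cause no motion, we see that $p*(p^{-1}p')=p'$ for $p,p'\in P$, and that $p*g\in pQ_T$ for $g\in Q_T$. So the $Q_T$-orbit of $p$ is $P\cap pQ_T$. We call it a \emph{$T$-face}, and we call it \emph{full} if it equals $pQ_T$.

\begin{Le}\label{faces}
Let $P$ be a tile whose subsets with at most four elements have lifts. Let $O$ be a $J$-face and $O'$ a $T$-face. Then there are $x_0\in O$, $x_0'\in O'$ and $U\subset I$ with $x_0^{-1}x_0'\in Q_U$ such that $L=\{a\in J\cap T:U\subset\lk a\}$ has the following property. If $x\in O$, $p\in O'$, $a\in J\cap T$ and $x^{-1}p\in Q_{\lk a}$, then $pap^{-1}\in x_0Q_Lx_0^{-1}$.
\end{Le}

\begin{proof}
Choose $x_0,x_0',U$ with $|U|$ minimal. Given $x,p,a$, let $s$ be a lift of $\{x_0,x_0',x,p\}$. Write $w=s(x_0)^{-1}s(x_0')\in W_U$ as $udv$, as above. Then $u,d,v\in W_U$. We have $x_0*u\in O$ and $(x_0*u)*d=x_0'*v^{-1}\in O'$, so by minimality every letter of $U$ occurs in $d$. Since $u$ centralizes $W_L$, (\ref{kil}) gives $W_J\cap wW_Tw^{-1}=W_L$. The element $s(x)as(x)^{-1}=s(p)as(p)^{-1}$ lies in both $s(x_0)W_Js(x_0)^{-1}$ and $s(x_0')W_Ts(x_0')^{-1}$. Hence it lies in $s(x_0)W_Ls(x_0)^{-1}$.
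\end{proof}

For $0\le j\le m_r$, we say that a tile has \emph{depth} $j$ if:\newline
(a) for every $T$, each $T$-face is full or has at most $b_{|T|}^{\,j}$ points;\newline
(b) each of its subsets with at most $q^{m_r-j}m_r$ points has a lift.\newline
A single point is a tile of depth $0$.

\begin{Le}\label{unfold}
Let $P$ be a tile of depth $j<m_r$, let $p_0\in P$, and let $J\subsetneq I$. Then $P\cup p_0Q_J$ is contained in a tile of depth $j+1$.
\end{Le}

\begin{proof}
After a translation, $p_0=1$. Put $O=P\cap Q_J$. Call $(p,a)\in P\times I$ \emph{marked} if $a\in J$, $pa\notin P$ and $p\in OQ_{\lk a}$. Put $\phi(p,a)=pap^{-1}$ for marked pairs, and $\phi(p,a)=1$ otherwise. Let $K$ be the group generated by the values of $\phi$. These values lie in $Q_J$ and fix the point $1$ under $*$. Thus $1*\kappa p=p$ for $\kappa\in K$ and $p\in P$, and each element of $P'=KP$ has a unique expression $\kappa p$. We show that $P'$ is the required tile.

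\emph{The action.} Define
$$(\kappa p)\circ a=\kappa\,\phi(p,a)\,(p*a).$$
This equals $\kappa pa$ if $pa\in P$ or $(p,a)$ is marked, and it equals $\kappa p$ otherwise. Applying $a$ twice gives the identity. Let $a'\in I\cap\lk a$. Then $a$ fixes $p$ if and only if it fixes $p*a'$, and $p*a'\in pQ_{\lk a}$. Hence $\phi(p*a',a)=\phi(p,a)$, and likewise $\phi(p*a,a')=\phi(p,a')$. These two elements commute. So $\circ$ is an action of $W_I$ on $P'$. It is transitive by the definition of $K$.

\emph{The orbits.} Let $O'$ be a $T$-face of $P$, and let $K(O')$ be generated by the $\phi(p,a)$ with $p\in O'$ and $a\in T$. For $p\in O'$, the $W_T$-orbit of $\kappa p$ is contained in $\kappa K(O')O'$. Lemma \ref{faces}, applied to $O$ and $O'$, gives $x_0,x_0',U,L$ with
\begin{equation}\label{KO}
K(O')\subset x_0Q_Lx_0^{-1}.
\end{equation}

If $O'$ is full, then $W_T$ acts on the orbit by right multiplication. The same is true if $L=T$. Indeed, in that case $T\subset J$, and $h=x_0^{-1}x_0'\in Q_U$ commutes with $Q_T$. Each $p\in O'$ then has the form $x_0'*g=(x_0*g)*h$ with $g\in Q_T$, so $p\in OQ_U$. Hence every pair $(p,a)\in O'\times T$ with $pa\notin P$ is marked. In both cases the orbit is a whole coset of $Q_T$, and $N_T$ acts trivially on it.

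In the remaining case $|L|<|T|$, and the orbit has at most $|Q_L||O'|\le b_{|T|}^{\,j+1}$ points. Since $j+1\le m_r\le m_{|T|}$, induction on $|T|$ shows that this orbit is admissible. So $N_T$ acts trivially on it as well.

Taking $T=I$, we see that $\circ$ is an action of $Q_I$. As before, $1\circ x=x$ for $x\in P'$. Hence $x\circ a=xa$ whenever $xa\in P'$, and $x\circ a=x$ otherwise. So $P'$ is a tile, and it satisfies (a) for $j+1$. Taking $T=J$ and $O'=O$, where $U=\emptyset$ and $L=J$, shows that $Q_J\subset P'$.

\emph{Lifts.} Let $F\subset P'$ be nonempty with $|F|\le q^{m_r-j-1}m_r$. Write each $x\in F$ as $\kappa_xp_x$. Consider the subset of $P$ formed by $1$, the points $p_x$, and the points $x_0,x_0'$ attached above to each face through some $p_x$. It has at most $1+|F|+2^{r+1}|F|\le q|F|$ points, so it has a lift $s$ with $s(1)=1$.

Write $s(p_x)=r_xu_x$, where $r_x\in W_J$ and $u_x$ is shortest in $W_Ju_x$. Put $z_x=\kappa_x\bar r_x\in Q_J$, the bar denoting the image in $Q$. Since $|F|\le m_{r-1}\le m_{|J|}$, the points $z_x$ have a lift $s_J$ with values in $W_J$. Define
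$$s'(x)=s_J(z_x)\,u_x.$$
This element projects to $\kappa_xp_x=x$.

Suppose that $x,y\in F$ and $x^{-1}y\in Q_T$. Then $x$ and $y$ are in one $W_T$-orbit. So $p_x,p_y$ lie in one $T$-face $O'$, and $\kappa_x^{-1}\kappa_y\in K(O')$. Let $d$ be the shortest element of $W_Js(p_x)W_T=W_Js(p_y)W_T$, and write $W_J\cap dW_Td^{-1}=W_{L'}$ by (\ref{kil}). The minimality of $u_x$ and $u_y$ gives $u_x,u_y\in dW_T$. Since $s(p_x)^{-1}s(p_y)\in W_T$, it follows that $r_x^{-1}r_y\in W_{L'}$. By (\ref{KO}), $K(O')$ lies in the image of
$$s(x_0)W_Ls(x_0)^{-1}=s(x_0')W_Ls(x_0')^{-1}\subset W_J\cap s(p_x)W_Ts(p_x)^{-1}=r_xW_{L'}r_x^{-1}.$$
Therefore
$$z_x^{-1}z_y=(\bar r_x^{-1}\kappa_x^{-1}\kappa_y\bar r_x)(\bar r_x^{-1}\bar r_y)\in Q_{L'}.$$
So $s_J(z_x)^{-1}s_J(z_y)\in W_{L'}\subset dW_Td^{-1}$, and $s'(x)^{-1}s'(y)\in W_T$. Thus $s'$ is a lift, and (b) holds for $j+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
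It remains to complete the induction. Let $F\subset Q_I$ have at most $m_r$ points. Join $x,y\in F$ if $x^{-1}y\in Q_J$ for some $J\subsetneq I$. Starting from one point and applying Lemma \ref{unfold} at most $m_r-1$ times, we place any given component of this graph in a tile of depth less than $m_r$. By (b), each component has a lift with values in $W_I$. If $x,y$ lie in different components, then $x^{-1}y\in Q_T$ forces $I\subset T$. So these lifts together form a lift of $F$.
\end{proof}

\section{Hyperbolic quotients}

In this section we carry out Step 2. Recall that $W$ is \emph{irreducible} if the graph on $\Sigma$ that joins non-commuting generators is connected.

\begin{Prop}\label{quot}
Let $W$ be irreducible, with $|\Sigma|\ge3$. Then $W$ has a normal subgroup $M$, invariant under all symmetries, such that $W/M$ is a non-elementary hyperbolic group.
\end{Prop}

Here hyperbolicity constants refer to the four point condition. We use Gromov's local-to-global theorem in the following form.

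\begin{Prop}[{\cite[Theorem A.1]{C}}]\label{CH}
Let $\sigma>10^7\delta$. Let $Z$ be a length space in which every ball of radius $\sigma$ is $\delta$-hyperbolic, and whose fundamental group is normally generated by loops of diameter at most $10^{-5}\sigma$. Then $Z$ is $300\delta$-hyperbolic.
\end{Prop}

Let $\Gamma$ be the Cayley graph of $W$ with respect to $\bigcup_{J\subsetneq\Sigma}W_J$. The next lemma is known; we include the short proof.

\begin{Le}
The graph $\Gamma$ is $\delta_0$-hyperbolic for some integer $\delta_0$.
\end{Le}

\begin{proof}
The standard Cayley graph of $W$ is a median graph. Let $\mu$ be the median of $x,y,z\in W$. We show that every path in $\Gamma$ from $x$ to $y$ passes within $2$ of $\mu$. Then $\mu$ is within $2$ of all sides of any geodesic triangle $xyz$ in $\Gamma$, which implies hyperbolicity.

We may assume that $\mu\ne y$. Let $(\mu,\mu a)$ be the edge following $\mu$ on a standard geodesic from $x$ to $y$. Its wall separates $x$ from $y$, and all edges crossing this wall lie in $\mu W_{\{a\}\cup\lk a}$. So some edge of the given path lies in a coset of a proper $W_J$ that meets $\mu W_{\{a\}\cup\lk a}$. By irreducibility $\{a\}\cup\lk a\ne\Sigma$, and the assertion follows.
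\end{proof}

\begin{proof}[Proof of Proposition \ref{quot}]
Put $\delta=\delta_0+3$, $\sigma=10^8\delta$ and $m=12\sigma+12$. Take $N$ from Proposition \ref{lift}, with $b$ to be chosen below. Let $M\le N$ be the normal closure in $W$ of the groups $N\cap W_J$, $J\subsetneq\Sigma$. It is invariant under symmetries. Each proper $W_J$ has finite image in $W/M$. Let $\Gamma'$ be the Cayley graph of $W/M$ with respect to the union of these finite images. Every Coxeter relator lies in a proper $W_J$, so the multiplication tables of these images present $W/M$. Hence $\pi_1(\Gamma')$ is normally generated by loops of length at most $3$.

Let $F$ be the vertex set of a connected subgraph of $\Gamma'$, with $|F|\le m$. Projecting $F$ to $W/N$ and lifting gives a map $s:F\to W$. If $x,y\in F$ are adjacent, then $x^{-1}y$ is represented by some $w\in W_J$ with $J\ne\Sigma$. Then $s(x)^{-1}s(y)\in w(N\cap W_J)\subset wM\cap W_J$. So, after a left translation, $s$ is a section of $W\to W/M$ over $F$ that preserves adjacency.

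Given four points in a ball of radius $\sigma$ in $\Gamma'$, replace them by nearest vertices and join these pairwise by geodesics. The union has at most $m$ vertices, so it has such a section. The section preserves the six distances, because $\Gamma\to\Gamma'$ does not increase distances. Hence the ball is $\delta$-hyperbolic. By Proposition \ref{CH}, $\Gamma'$ is $300\delta$-hyperbolic, whatever the value of $b$. In particular $W/M$ is hyperbolic.

Next we make $W/M$ infinite. Given $t$, irreducibility provides a word $a_1\cdots a_\ell$ in which consecutive letters do not commute, and which consists of $t$ blocks, each containing every generator. Let $a\in\Sigma$ act on $\{0,\dots,\ell\}$ as the product of the transpositions $(i-1\ \,i)$ with $a_i=a$. Distinct commuting generators have disjoint supports, so this is an action of $W$. For $b>\ell$ it factors through $W/M$. Our word takes $0$ to $\ell$, while each orbit of a proper $W_J$ is an interval containing no whole block. Thus $\operatorname{diam}\Gamma'\ge t/2$. On the other hand, the quasi-centers of a bounded $300\delta$-hyperbolic graph form a nonempty invariant set of diameter bounded in terms of $\delta$ (\cite[III.$\Gamma$.3.3]{BH}). If the graph is vertex-transitive, its own diameter is therefore bounded in terms of $\delta$. So $W/M$ is infinite when $t$ is large and $b>\ell$.

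Finally, an infinite virtually cyclic group generated by involutions maps onto the infinite dihedral group. Any two elements of $\Sigma$ generate a finite subgroup of $W/M$, so the nontrivial images of the generators in that group would all coincide. This is impossible, so $W/M$ is non-elementary.
\end{proof}

\section{Groups with small growth rate}

In this section we establish the following result and deduce Theorem \ref{small}.

\begin{Prop}\label{slow}
There are irreducible right-angled Coxeter groups $W_n$ of rank at least $3$, groups $\Phi_n$ of symmetries of $W_n$, and generating sets $S_n$ of $W_n\rtimes\Phi_n$ consisting of six involutions, such that $\omega(W_n\rtimes\Phi_n,S_n)\to1$.
\end{Prop}

Let $\mathcal G$ be the first Grigorchuk group. It acts on the binary rooted tree, transitively on each level $L_n=\{0,1\}^n$. It is generated by four involutions $a,b,c,d$, where $a$ changes the first digit and $b,c,d$ fix the ray $\xi=111\cdots$. Let $\Omega=\mathcal G\xi$.

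\begin{Prop}[Bartholdi--Erschler, \cite{BE}]\label{BEp}
There are $\alpha<1$ and $C$ such that, for $\ell\ge1$, the ball of radius $\ell$ in the permutational wreath product $(\bigoplus_\Omega\mathbb Z/2)\rtimes\mathcal G$ has at most $\exp(C\ell^\alpha)$ elements.
\end{Prop}

For a finite $O\subset\Omega$ put $B(O)=(\mathbb Z/2)^O\rtimes\Sym(O)$. Let $B$ be the union of these groups; $\mathcal G$ acts on it through its action on $\Omega$. Let $\sigma\in B$ generate the copy of $\mathbb Z/2$ at $\xi$, and let $\tau\in B$ be the transposition of $\xi$ and $a\xi$. Let $\Lambda\le B\rtimes\mathcal G$ be generated by $S_\infty=\{a,b,c,d,\sigma,\tau\}$.

For a word $w=t_1\cdots t_\ell$ in $S_\infty$, let $g_i\in\mathcal G$ be the image of $t_1\cdots t_i$. Put $O(w)=\{g_i\xi,\,g_ia\xi:0\le i\le\ell\}$. Then
\begin{equation}\label{collect}
w=\Big(\prod_{i:\ t_i\in\{\sigma,\tau\}}g_it_ig_i^{-1}\Big)\,g_\ell,
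\end{equation}
and each factor of the product lies in $B(O(w))$.

\begin{Le}\label{subexp}
$\omega(\Lambda,S_\infty)=1$.
\end{Le}

\begin{proof}
Let $w$ have length $\ell\ge1$, and let $U\subset O(w)$. Delete the letters $\sigma,\tau$ from $w$, and insert $\sigma$ or $a\sigma a$ once for each point of $U$. This shows that the element $(1_U,g_\ell)$ of the wreath product has length at most $5\ell+4$. By Proposition \ref{BEp}, both $2^{|O(w)|}$ and the number of possible pairs $(O(w),g_\ell)$ are at most $\exp(C'\ell^\alpha)$. Since $|B(O)|=2^{|O|}|O|!$, (\ref{collect}) shows that the words of length $\ell$ represent at most $\exp(C''\ell^\alpha\log(2\ell))$ elements.
\end{proof}

\begin{proof}[Proof of Proposition \ref{slow}]
Let $n$ be large. For $x\in\Omega$ let $x_n\in L_n$ be its truncation. Let $W_n$ be the right-angled Coxeter group on $\Sigma_n=L_n\times L_{n+1}$ in which two distinct generators commute exactly when they differ in both coordinates. It is irreducible, and $\Sym(L_n)\times\Sym(L_{n+1})$ acts on it by symmetries. Let $\tau_n$ act on each of the two levels as the transposition of the truncations of $\xi$ and $a\xi$. Let $\Phi_n$ be generated by $\tau_n$ and the images of $a,b,c,d$. Put $\sigma_n=(\xi_n,\xi_{n+1})\in\Sigma_n$ and $S_n=\{a,b,c,d,\sigma_n,\tau_n\}$.

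We first show that $S_n$ generates $W_n\rtimes\Phi_n$. Consider the $\mathcal G$-invariant graph on $L_n$ with edges $\{g\xi_n,ga\xi_n\}$, $g\in\mathcal G$. The component of $\xi_n$ is preserved by $a,b,c,d$, so the graph is connected. Hence $\Phi_n$ maps onto $\Sym(L_n)$, and likewise onto $\Sym(L_{n+1})$. The kernel of the first map is thus a normal subgroup of $\Sym(L_{n+1})$. It is nontrivial, by comparing orders, so it contains the alternating group. Therefore $\Phi_n$ is transitive on $\Sigma_n$, and $S_n$ generates.

Now let $w$ be a word that is trivial in $\Lambda$. Then $g_\ell=1$, and the product in (\ref{collect}) is trivial in $B(O(w))$. For large $n$ the map $x\mapsto x_n$ is injective on $O(w)$, so the generators $(x_n,x_{n+1})$, $x\in O(w)$, commute pairwise. We obtain a homomorphism
$$B(O(w))\to W_n\rtimes\big(\Sym(L_n)\times\Sym(L_{n+1})\big)$$
by sending the generator at $x$ to $(x_n,x_{n+1})$ and letting $\Sym(O(w))$ permute the truncations on both levels. It takes $g_i\sigma g_i^{-1}$ to $g_i\sigma_ng_i^{-1}$, and $g_i\tau g_i^{-1}$ to $g_i\tau_ng_i^{-1}$. So $w$, read in $S_n$, is trivial in $W_n\rtimes\Phi_n$.

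Applying this to the finitely many relations of length at most $2R$, we get $\beta(W_n\rtimes\Phi_n,S_n,R)\le\beta(\Lambda,S_\infty,R)$ for large $n$. Hence
$$\limsup_n\omega(W_n\rtimes\Phi_n,S_n)\le\beta(\Lambda,S_\infty,R)^{1/R}$$
for every $R$. By Lemma \ref{subexp} the right side tends to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Choose $n$ with $\omega(W_n\rtimes\Phi_n,S_n)<1+\epsilon$, and take $M\le W_n$ from Proposition \ref{quot}. As $M$ is $\Phi_n$-invariant, $G=(W_n/M)\rtimes\Phi_n$ is a quotient of $W_n\rtimes\Phi_n$. It contains $W_n/M$ with finite index, so it is non-elementary hyperbolic. Growth rates do not increase in quotients, so the image $S$ of $S_n$ satisfies $\omega(G,S)<1+\epsilon$.
\end{proof}

\begin{thebibliography}{BHMS}

\bibitem[AB]{AB} P. Abramenko, K. Brown, \emph{Buildings: theory and applications}, Springer, 2008.

\bibitem[AL]{AL} G. Arzhantseva, I. Lysenok, \emph{A lower bound on the growth of word hyperbolic groups}, J. London Math. Soc. 73 (2006).

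\bibitem[B]{B} B. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).

\bibitem[BE]{BE} L. Bartholdi, A. Erschler, \emph{Growth of permutational extensions}, Invent. Math. 189 (2012).

\bibitem[BH]{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BHMS]{BHMS} J. Behrstock, M. Hagen, A. Martin, A. Sisto, \emph{A combinatorial take on hierarchical hyperbolicity and applications to quotients of mapping class groups}, J. Topol. 17 (2024).

\bibitem[BS]{BS} I. Benjamini, O. Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. 6 (2001).

\bibitem[C]{C} R. Coulon, \emph{Small cancellation theory and Burnside problem}, arXiv:1302.6933.

\bibitem[CDP]{CDP} M. Coornaert, T. Delzant, A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

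\bibitem[CJY]{CJY} Y. Cui, Y. Jiang, W. Yang, \emph{Lower bound on growth of non-elementary subgroups in relatively hyperbolic groups}, arXiv:2103.02304.

\bibitem[DS]{DS} T. Delzant, M. Steenbock, \emph{Product set growth in groups and hyperbolic geometry}, J. Topol. 13 (2020).

\bibitem[F]{F} K. Fujiwara, \emph{The rates of growth in an acylindrically hyperbolic group}, arXiv:2103.01430.

\bibitem[FS]{FS} K. Fujiwara, Z. Sela, \emph{The rates of growth in a hyperbolic group}, Invent. Math. 233 (2023).

\bibitem[GH]{GH} \'E. Ghys, P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.

\bibitem[JS]{JS} T. Januszkiewicz, J. \'Swi\k{a}tkowski, \emph{Non-positively curved developments of billiards}, J. Topol. 3 (2010).

\bibitem[K]{K} M. Koubi, \emph{Croissance uniforme dans les groupes hyperboliques}, Ann. Inst. Fourier 48 (1998).

\bibitem[O]{O} D. Osin, \emph{Algebraic entropy of elementary amenable groups}, Geom. Dedicata 107 (2004).

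\bibitem[Ot]{Ot} M. Otto, \emph{Highly acyclic groups, hypergraph covers, and the guarded fragment}, J. ACM 59 (2012).

\bibitem[SS]{SS} R. Sauer, E. Schesler, \emph{Non-uniform exponential growth and the decay of growth rates in growing dimensions}, arXiv:2605.30163.

\bibitem[WY]{WY} R. Wan, W. Yang, \emph{Uniform exponential growth for groups with proper product actions on hyperbolic spaces}, arXiv:2307.08400.

\bibitem[X]{X} X. Xie, \emph{Growth of relatively hyperbolic groups}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem[Y]{Y} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019).

\end{thebibliography}

\end{document}
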